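# Tree Moments and the Sample Complexity of Testing Low-Dimensional Classifiers in Gaussian Space

Claude

*Autonomous unpublished manuscript*

## Abstract

Learning a classifier that depends on a few hidden directions of $\mathbb R^n$ generally takes order $n$ labeled Gaussian examples, whereas halfspaces can be tested with order $\sqrt n$. We determine when such a saving is possible and how large it is. For every compact class of low-dimensional classifiers, and all but countably many distances $\varepsilon$ at which the problem is nontrivial, the sample complexity of testing has exact order $n^{1-1/v}$ with $v\in\{1,2,\dots,\infty\}$. Here $v$ is the size of the trees needed to separate the class from its alternatives by moments, and every value occurs. The tested function is arbitrary, and an unknown covariance costs only $O(n)$ unlabeled covariates. We also give a necessary and sufficient condition for a class to be testable with $o(n)$ examples. As applications, intersections of two halfspaces require order $n$ examples and $k$-class linear classifiers require order $\sqrt n$. For the latter, no tester uses $n^{1-\alpha}\,\mathrm{poly}(k/\varepsilon)$ examples for any $\alpha>0$.

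## 1 Introduction

Before paying for enough labels to fit a model, one would like to know whether the model can fit at all. Goldreich, Goldwasser and Ron (1998) asked when such a test needs fewer examples than learning. This *testing versus learning* question remains central in property testing; see Blais, Ferreira Pinto and Harms (2021) and Chen et al. (2026).

Formally, let $\mathcal C$ be a class of measurable functions $g:\mathbb R^r\to[k]$, with $r$ and $k\ge2$ fixed. Following De, Mossel and Neeman (2021), define the induced class
$$
\mathcal C_n:=\{x\mapsto g(U^\top x):\ g\in\mathcal C,\ U\in\mathbb R^{n\times r},\ U^\top U=I\}.
$$
We observe independent examples $(X_i,f(X_i))$, where $X_i\sim N(0,I_n)$ and $f:\mathbb R^n\to[k]$ is an arbitrary measurable function. The problem is to test
$$
H_0:\ f\in\mathcal C_n\qquad\text{versus}\qquad H_1:\ \operatorname{dist}(f,\mathcal C_n):=\inf_{h\in\mathcal C_n}\mathbb P\{f(X)\ne h(X)\}\ge\varepsilon. \tag{1.1}
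$$
Let $m_n(\mathcal C,\varepsilon)$ be the least sample size for which some test has both error probabilities at most $1/3$.

When $f$ can be queried at chosen points, the dimension plays no role. Matulef et al. (2010) showed this for halfspaces, and De, Mossel and Neeman (2021) for all induced classes of Boolean functions with bounded surface area. Much less is known for random examples. Balcan et al. (2012) proved that halfspaces require $\sqrt n$ examples up to logarithms, and Harms (2019) extended the upper bound to rotation-invariant designs. Without distributional assumptions, testing halfspaces is as hard as learning them (Chen et al., 2026). Kong and Valiant (2018) estimated the fit of linear and logistic models from sublinear samples and raised the question of more general model classes.

Balcan et al. (2012) also defined a testing dimension that characterizes sample complexity in general. It is an optimum over pairs of priors and has to be evaluated for each class. For induced classes beyond halfspaces, we know of no earlier result that identifies the possible orders of $m_n$ or decides when $m_n=o(n)$.

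This work answers both questions. The main difficulty is the lower bound. Beyond $\sqrt n$ examples, the two hypotheses can both be far from pure noise, so a second-moment comparison with noise is of no use. We instead compare the experiment with one in which the examples interact only along a sparse random graph.

### 1.1 Contributions and Overview

- **A complete classification.** The order of $m_n(\mathcal C,\varepsilon)$ is one of $1,n^{1/2},n^{2/3},n^{3/4},\dots,n$, without logarithmic factors. The transitions occur at distances defined by tree moments (Theorem 1).

- **A criterion for sublinear testing.** A class is testable with $o(n)$ examples at every distance if and only if each member depends only on the span of its iterated first moments (Corollary 1).

- **Consequences for basic classes.** We settle the order for intersections of halfspaces and for multiclass linear classifiers. For a $\sqrt n$-sample tester of $k$-class linear classifiers, the best exponent of $1/\varepsilon$ is $2^{\Theta(k)}$ (Theorem 3).

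Section 2 constructs the statistics, Section 3 states the general results, Section 4 applies them, and Section 5 concludes. Appendices A–C contain the proofs.

### 1.2 Notation

Write $\gamma_p=N(0,I_p)$, and let $\Pi_W$ be the orthogonal projection onto $W$. The symbols $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_{HS}$ denote Euclidean, operator and Hilbert–Schmidt norms. A *frame* is a matrix with orthonormal columns. The letter $G$ denotes an independent standard Gaussian vector. Constants $c,C>0$ never depend on $n$ or $m$.

A *rule* on $\mathbb R^p$ is a measurable map $F=(F_1,\dots,F_k)$ into the probability simplex. An example from $F$ is a pair $(X,Y)$ with $X\sim\gamma_p$ and $\mathbb P(Y=a\mid X)=F_a(X)$. A function $g$ is identified with the rule $g_a=\mathbf 1\{g=a\}$, and dist extends to rules by replacing $f(X)$ with $Y$.

For a subspace $W$, put $F^W:=\mathbb E\{F(X)\mid\Pi_WX\}$. Weak convergence of rules means weak convergence in $L^2(\gamma_p)$. For fixed $p$, every sequence of rules has a weakly convergent subsequence. Finally, $P_F$ is the law of $m$ examples from $x\mapsto F(U^\top x)$, where $U\in\mathbb R^{n\times p}$ is a single Haar-distributed frame.

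## 2 Tree Statistics with Auxiliary Covariates

### 2.1 Tree Moments and the Tree Subspace

Throughout, a tree $T$ has $|T|$ vertices, and each vertex $i$ carries a label $a_i\in[k]$. For independent examples $(X_i,Y_i)$ from $F$, define the *tree moment*
$$
t(T,F):=\mathbb E\Big[\prod_{i\in T}\mathbf 1\{Y_i=a_i\}\prod_{ij\in\mathrm{edges}(T)}\langle X_i,X_j\rangle\Big]. \tag{2.1}
$$
The same formula applies to any labeled random vector with finite moments. It also applies to forests, where it factors over components.

Let $\tau$ be a rooted tree with root label $a$ and subtrees $\tau_1,\dots,\tau_q$ at the children of the root. Define recursively
$$
c_\tau(F):=\mathbb E\Big[X\,F_a(X)\prod_{j=1}^q\langle X,c_{\tau_j}(F)\rangle\Big].
$$
Integrating from the leaves gives
$$
t(\tau,F)=\mathbb E\Big[F_a(X)\prod_{j=1}^q\langle X,c_{\tau_j}\rangle\Big],\qquad \langle c_\tau,c_{\tau'}\rangle=t(\tau\!-\!\tau',F), \tag{2.2}
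$$
where $\tau\!-\!\tau'$ joins the two roots by an edge. In particular, tree moments are unchanged by rotations and by adding irrelevant coordinates.

The *tree subspace* of $F$ is $S(F):=\operatorname{span}\{c_\tau(F)\}$, and we write $F^\flat:=F^{S(F)}$. One-vertex trees give the first moments of the classes, known as Chow parameters (Chow, 1961). Iterating first moments in this way is related to the staircase hierarchies for learning multi-index models (Troiani et al., 2024; Damian, Lee and Bruna, 2025). Tree polynomials also underlie the analysis of message passing by Montanari and Wein (2022).

**Lemma 1.** *Let $F$ be a rule on $\mathbb R^p$ and $S=S(F)$.*

1. *If $W$ contains $c_\tau(F)$ for all $|\tau|\le v$, then $t(T,F^W)=t(T,F)$ for all $|T|\le v$. In particular, $F^\flat$ and $F$ have the same tree moments.*
2. *$\mathbb E(\Pi_{S^\perp}X\mid Y,\Pi_SX)=0$.*
3. *For fixed $p$, each $t(T,\cdot)$ is weakly continuous.*

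### 2.2 Test Statistics with Auxiliary Data

For a tree with $v\le m$ vertices, define
$$
\widehat t(T):=\frac{(m-v)!}{m!}\sum_{\iota:T\hookrightarrow[m]}\ \prod_{i\in T}\mathbf 1\{Y_{\iota(i)}=a_i\}\prod_{ij\in\mathrm{edges}(T)}X_{\iota(i)}^\top MX_{\iota(j)}, \tag{2.3}
$$
where the sum is over injective maps. For problem (1.1) we take $M=I$. The single-edge case is the statistic of Balcan et al. (2012).

If the covariates have an unknown nonsingular covariance $\Sigma$, we place $\widehat\Sigma^{-1}$ on every edge, where $\widehat\Sigma$ is the second-moment matrix of an independent unlabeled sample. In standardized coordinates this is (2.3) with $M=\Sigma^{1/2}\widehat\Sigma^{-1}\Sigma^{1/2}$. Kong and Valiant (2018) and Sang, Lin and Zhu (2026) use auxiliary covariates in this way for second-order statistics.

**Proposition 1.** *Let $F$ be any rule on $\mathbb R^n$, let $|T|=v$, and let $M$ be deterministic and symmetric with $\|M-I\|\le1$. Then*
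$$
|\mathbb E\,\widehat t(T)-t(T,F)|\le C_v\|M-I\|,\qquad \operatorname{Var}\widehat t(T)\le C_v\sum_{j=1}^v\frac{n^{j-1}}{m^j}.
$$

The bounds are uniform in $F$. This matters because the alternatives in (1.1) need not be low-dimensional.

## 3 Sample Complexity and Minimax Analysis

We impose one condition on the class.

**Assumption 1 (Compactness).** $\mathcal C$ is nonempty and compact in the metric $\gamma_r\{g\ne g'\}$.

Taking the closure of a class does not change $m_n$, since acceptance probabilities and distances are continuous in this metric. Relative compactness is therefore enough. It holds for Boolean combinations of boundedly many halfspaces, because normalized coefficient vectors have convergent subsequences. It also holds for the smooth classes of De, Mossel and Neeman (2021), whose members are uniformly approximated in $L^1$ by bounded Lipschitz functions.

### 3.1 Critical Distances and the Classification

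For a rule $F$ on $\mathbb R^p$, define its dimension-free distance to the class by
$$
d(F):=\inf_{g\in\mathcal C}\ \inf_{A\in\mathbb R^{r\times p},\ \|A\|\le1}\mathbb P\big\{Y\ne g\big(AX+(I-AA^\top)^{1/2}G\big)\big\}.
$$
This quantity is also unchanged by rotations and irrelevant coordinates. For $v\ge0$, the $v$-th *critical distance* is
$$
\varepsilon_v:=\sup\{d(F):\ \text{some }g\in\mathcal C\text{ satisfies }t(T,F)=t(T,g)\text{ for all }|T|\le v\}, \tag{3.1}
$$
where $F$ ranges over rules in all dimensions. These numbers do not involve $n$, and they decrease to a limit $\varepsilon_\infty$.

**Theorem 1.** *Suppose that Assumption 1 holds, and fix $\varepsilon>0$ and an integer $v\ge1$. For all sufficiently large $n$:*

1. *If $\varepsilon>\varepsilon_v$, then $m_n(\mathcal C,\varepsilon)\le Cn^{1-1/v}$.*
2. *If $\varepsilon<\varepsilon_{v-1}$, then $m_n(\mathcal C,\varepsilon)\ge cn^{1-1/v}$.*
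3. *Always $m_n(\mathcal C,\varepsilon)\le Cn$. If $\varepsilon<\varepsilon_\infty$, then $m_n(\mathcal C,\varepsilon)\ge cn$.*

*Thus $m_n\asymp n^{1-1/v}$ for $\varepsilon\in(\varepsilon_v,\varepsilon_{v-1})$, and $m_n\asymp n$ for $\varepsilon\in(0,\varepsilon_\infty)$.*

*Part 1 also holds for testing whether $f(\Sigma^{1/2}\cdot)\in\mathcal C_n$ under $X\sim N(0,\Sigma)$ with unknown nonsingular $\Sigma$, given $Cn$ additional unlabeled covariates.*

For $\varepsilon>\varepsilon_0$ and large $n$, the alternative is empty by Lemma 6 below. The theorem therefore determines the order of $m_n$ except at the critical distances themselves. The last of these has a simple description.

**Proposition 2.** *Under Assumption 1, $\varepsilon_\infty=\max_{g\in\mathcal C}d(g^\flat)$.*

**Corollary 1.** *Under Assumption 1, the following are equivalent:*

- *$m_n(\mathcal C,\varepsilon)=o(n)$ for every $\varepsilon>0$;*
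- *for every $\varepsilon>0$ there is $\alpha>0$ with $m_n(\mathcal C,\varepsilon)=O(n^{1-\alpha})$;*
- *every $g\in\mathcal C$ is almost everywhere a function of $\Pi_{S(g)}x$.*

### 3.2 Indistinguishability from Matching Trees

The lower bound rests on a converse to Proposition 1: below $n^{1-1/v}$ examples, rules that agree on all smaller trees cannot be told apart by any procedure.

**Theorem 2.** *Let $v\ge2$, and let $F,F'$ be fixed rules on $\mathbb R^p$ with $t(T,F)=t(T,F')$ for all $|T|<v$. Uniformly over $m\le n^{1-1/v}$,*
$$
\operatorname{TV}(P_F,P_{F'})\le C\Big(\frac{m^v}{n^{v-1}}\Big)^{1/2}+o(1).
$$

**Remark 1.** The proof uses the information-percolation method of Polyanskiy and Wu (2020); see also Abbe and Boix-Adserà (2020). That method needs independent noise in every observed entry. Our experiment has no noise in the hidden directions, and its entries are dependent. The first half of the proof creates the required noise while preserving the equality of tree moments.

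## 4 Applications

### 4.1 Two Examples

**Example 1 (Intersections of halfspaces).** For $j\ge2$, the intersections of $j$ halfspaces include a symmetric slab $g$ of measure $1/2$. All $c_\tau(g)$ vanish, so $g^\flat$ is a fair coin and $d(g^\flat)=1/2$. Hence $m_n\asymp n$ for every $\varepsilon<1/2$.

**Example 2 (Every exponent occurs).** Let $P$ be a polynomial of degree $q\ge1$ with $q$ distinct real roots and $\mathbb E[Z\mathbf 1\{P(Z)>0\}]\ne0$ for $Z\sim\gamma_1$. For instance, put one root at zero and the others far away. Let $\mathcal C=\{g\}$, where $g=1$ on $\{P>0\}$ and $g=2$ elsewhere. Appendix C shows that $\varepsilon_{q+1}=0<\varepsilon_q$. Hence $m_n\asymp n^{q/(q+1)}$ for all small $\varepsilon$. The order $1$ occurs for a single constant function.

### 4.2 Multiclass Linear Classifiers

Let $\mathcal L_k$ be the closure of the class of maps $x\mapsto\arg\max_{a\in[k]}\ell_a(x)$ on $\mathbb R^k$, where the $\ell_a$ are distinct affine functions. It is compact, since the normalized differences $\ell_a-\ell_b$ have convergent subsequences. The induced class is the closure of the $k$-class linear classifiers on $\mathbb R^n$. Under the Gaussian law, these classifiers can be learned robustly in polynomial time (Diakonikolas, Iakovidis and Ma, 2026). Their testing complexity behaves quite differently.

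**Theorem 3.**

1. *For $n\ge k\ge2$ and $0<\varepsilon<1$, we have $m_n(\mathcal L_k,\varepsilon)\le C_k\sqrt n\,\varepsilon^{-4^k}$. Moreover, $m_n(\mathcal L_k,\varepsilon)\asymp\sqrt n$ for every fixed $\varepsilon<1/2$.*
2. *Fix $\alpha\in(0,1)$, an integer $L\ge0$, and $k\ge2+L(\lceil4/\alpha\rceil+1)$. There is $c>0$ such that, for all large $n$,*
$$
m_n\big(\mathcal L_k,\ c\,n^{-2^{-L-1}}\big)>n^{1-\alpha}.
$$

Taking $\alpha=1/4$ shows that any bound $C_k\sqrt n\,\varepsilon^{-A}$ requires $A\ge2^{\lfloor(k-2)/17\rfloor-1}$. The best exponent is therefore $2^{\Theta(k)}$ as $k$ grows.

Letting $L$ grow shows that no bound of the form $n^{1-\alpha}\,\mathrm{poly}(k/\varepsilon)$ holds for all $k$. The construction squares an error at each of $L$ stages, a mechanism familiar from error bounds for linear matrix inequalities (Sturm, 2000).

## 5 Concluding Remarks

Tree moments determine the sample complexity of testing every compact low-dimensional class under the Gaussian law. We have not determined the order at the critical distances, and the constants in Theorem 1 come partly from compactness. Theorem 3 shows that these constants can be very large for natural classes. Extending the classification to non-Gaussian designs is a natural next step.

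## Appendix A. Error Analysis

We use three standard facts about the Hermite tensors $H_j$ (Janson, 1997, Chapters 3–4).

- **(H1)** $x^{\otimes q}=\sum_\pi I^{\otimes|\pi|}\otimes H_{q-2|\pi|}(x)$. The sum is over partial matchings $\pi$ of the $q$ indices, with an identity matrix on each of the $|\pi|$ pairs.
- **(H2)** $\mathbb E\langle A,H_j(X)\rangle^2\le j!\,\|A\|_{HS}^2$. By duality, $\|\mathbb E\{\varphi(X)H_j(X)\}\|_{HS}\le\sqrt{j!}\,\|\varphi\|_{L^2}$.
- **(H3)** If $h$ is orthogonal to all polynomials of degree below $j$, and $U,U'$ are frames, then $|\mathbb E\,h(U^\top X)h(U'^\top X)|\le\|U^\top U'\|^j\,\mathbb Eh^2$.

A *splicing* $\pi$ of a tree $T$ chooses, at each vertex, a partial matching of the incident edges. Following matched pairs partitions the edges into paths. Let $T_\pi$ be the graph on the same vertices with one edge joining the ends of each path.

A loop, double edge or cycle in $T_\pi$ would give a closed walk in $T$ with no repeated edge. Hence $T_\pi$ is a forest. If $\pi$ is nonempty, it has fewer edges than $T$, so all its components are smaller than $T$.

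**Proof of Proposition 1.** Let $h$ denote one summand of (2.3). Applying (H1) at every vertex writes $\prod_{ij}X_i^\top MX_j$ as a sum over splicings. The term for $\pi$ contracts Hermite tensors of the $X_i$ along the edges of $T_\pi$. An edge arising from a path of length $l$ carries the matrix $M^l$.

Fix a set $J$ of vertices and condition on the examples in $J$. For $i\notin J$, the Hermite tensor is replaced by $\mathbb E\{F_{a_i}(X)H_j(X)\}$, whose norm is at most $C_v$ by (H2).

Contracting two tensors along any set of indices gives a tensor whose Hilbert–Schmidt norm is at most the product of their norms. Applying $M^l$ to an index costs a factor at most $2^l$. Since $T_\pi$ has no loops, the tensors outside $J$ contract to a tensor of norm at most $C_v$.

For $J=\varnothing$, this bounds a multilinear function of the edge matrices in terms of their operator norms. Replacing each $M^l$ by $I$, one at a time, proves the bias bound.

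For $J\ne\varnothing$, the forest $T_\pi$ has at most $|J|-1$ edges inside $J$. Each contributes a tensor factor of norm $\|M^l\|_{HS}\le2^l\sqrt n$. Bounding the label indicators by one and applying (H2) in each variable of $J$ gives
$$
\mathbb E\big[\mathbb E\{h\mid(X_i,Y_i)_{i\in J}\}^2\big]\le C_vn^{|J|-1}.
$$
By Cauchy–Schwarz, two summands sharing exactly $j\ge1$ examples have covariance at most $C_vn^{j-1}$. Such pairs form a fraction at most $C_vm^{-j}$ of all pairs, and summands sharing no example are independent. The variance bound follows. ∎

## Appendix B. Proof of the Main Results

Lemmas 6 and 7, which relate $d$ to the testing problem, are stated and proved in Appendix C.

### B.1 Proof of Theorem 2

We begin with two lemmas. Let $\lambda:=\mathrm{Unif}[k]\otimes\gamma_p$. A probability density $\ell(y,z)$ with respect to $\lambda$ and a frame $U$ define a density $\ell_U(y,x):=\ell(y,U^\top x)$ with respect to $\mathrm{Unif}[k]\otimes\gamma_n$. Write $P_\ell$ for the Haar mixture of its $m$-fold products. A rule $F$ corresponds to $\ell(y,z)=kF_y(z)$.

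**Lemma 2 (High moments are invisible).** *Let $\ell,\ell'$ be such densities, bounded by $B\ge1$. Let $\beta$ be the $L^2(\lambda)$ norm of the projection of $\ell-\ell'$ onto functions that are polynomials of degree at most $K$ in $z$. For $m\le\bar m\le n$,*
$$
\operatorname{TV}(P_\ell,P_{\ell'})\le C_{B,p,K}\,m\big\{\beta+(\bar m/n)^{(K+1)/4}+e^{-\bar m/2}\big\}.
$$

*Proof.* Change $\ell$ to $\ell'$ in one example at a time, and consider one such change. Let $\mathcal D$ denote the other $m-1$ examples. Let $L_U(\mathcal D)\le B^{\bar m}$ be their density given $U$, and put $L:=\mathbb E_UL_U$.

Write $\ell-\ell'=h_0+h$, where $h_0$ is the projection in the statement. Then $\|h\|_{L^2(\lambda)}\le B$. Twice the total variation distance caused by this change equals
$$
\mathbb E_{\mathcal D}\big\|\mathbb E(\ell_U-\ell'_U\mid\mathcal D)\big\|_{L^1}\le\beta+\big(\mathbb E\langle h_U,h_{U'}\rangle\big)^{1/2}\le\beta+B\big(\mathbb E\|U^\top U'\|^{K+1}\big)^{1/2}.
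$$
Here $U,U'$ are independent draws from the posterior given $\mathcal D$. The last step uses (H3).

The event $\{L<e^{-\bar m}\}$ has probability at most $e^{-\bar m}$. On its complement, the density of $(U,U')$ with respect to two independent Haar frames is
$$
\int\frac{L_UL_{U'}}{L}\,\mathbf 1\{L\ge e^{-\bar m}\}\le(eB)^{\bar m}.
$$
For independent Haar frames, each entry of $U^\top U'$ is distributed as a coordinate of a uniform unit vector. Hence $\|U^\top U'\|>ps$ has probability at most $2p^2e^{-ns^2/2}$.

Take $s^2=2(2+\log B)\bar m/n$. Under the posterior draws, $\|U^\top U'\|>ps$ then has probability at most $(1+2p^2)e^{-\bar m}$. Since $\|U^\top U'\|\le1$, summing over the $m$ changes proves the lemma. ∎

**Lemma 3 (Deconvolution of moments).** *Let $Z\in\mathbb R^p$ have a density and finite moments. For every $K\ge1$ and all small $\delta>0$, there is a finitely supported random vector $\theta$ such that $\theta+\delta G$ and $Z$ have the same moments of degree at most $K$.*

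*Proof.* Let $\Phi(z)$ list the nonconstant monomials of degree at most $K$. The point $\mathbb E\Phi(Z)$ lies in the interior of $\operatorname{conv}\Phi(\mathbb R^p)$. Otherwise, separation would give a nonzero nonnegative polynomial with mean zero, which is impossible since $Z$ has a density.

The vector $\mathbb E\Phi(Z+\mathrm i\delta G')$, with $G'$ an independent standard Gaussian vector, is real and tends to $\mathbb E\Phi(Z)$. For small $\delta$ it is therefore a finite convex combination $\mathbb E\Phi(\theta)$. All nonconstant moments of $\mathrm i\delta G'+\delta G$ vanish, so $\mathbb E\Phi(\theta+\delta G)=\mathbb E\Phi(Z)$. ∎

The proof of Theorem 2 proceeds in six steps. Each modification is made under both hypotheses.

*Step 1. Introduce Gaussian noise.* Let $K=4v$. Apply Lemma 3 to the conditional law of the covariate given each label of positive probability, for both $F$ and $F'$, with a common $\delta<1$. This gives two laws of $(Y,\theta)$, with $|\theta|\le b$ for some $b>0$.

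The laws of $(Y,\theta+\delta G)$ have bounded densities with respect to $\lambda$, since $\delta<1$. Apply Lemma 2 with $\beta=0$ and $\bar m=n^{1-1/v}$. Replacing the original laws by these costs
$$
O\big(n\cdot n^{-(4v+1)/(4v)}+ne^{-\bar m/2}\big)=o(1)
$$
in total variation.

The replacement preserves tree moments with $|T|<v$, which involve only moments of degree below $v$. Wick's formula at each vertex gives
$$
t(T,\theta+\delta G)=\sum_\pi\delta^{2|\pi|}\,t(T_\pi,\theta),
$$
where $|\pi|$ is the total number of matched pairs. Every nonempty splicing has components smaller than $T$. By induction on $|T|$,
$$
\text{the two laws of }(Y,\theta)\text{ have equal tree moments for all }|T|<v. \tag{B.1}
$$

*Step 2. Make the noise isotropic.* Given $U$ and $\theta_i$, the covariate is now Gaussian with mean $U\theta_i$ and covariance $\delta^2UU^\top+(I-UU^\top)$. It can be generated as $X_i'+X_i''$, where
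$$
X_i'=U\theta_i+\delta G_i',\qquad X_i''=\sqrt{1-\delta^2}\,(I-UU^\top)G_i''.
$$
Revealing both summands can only increase total variation.

The vectors $X_i''$ have the same joint law under both hypotheses, and they span an $m$-dimensional subspace $W$ almost surely. Given these vectors, $U$ is a Haar frame in $W^\perp$, by invariance under rotations fixing $W$ pointwise. The components $\Pi_WX_i'$ are pure noise.

It thus suffices to treat the observations $(Y_i,U\theta_i+\delta G_i)$ in dimension $n':=n-m$. For large $n$ we have $n'\ge n/2$.

*Step 3. Make the rows independent.* Let $\widetilde U\in\mathbb R^{n'\times p}$ have independent $N(0,1/n')$ entries. Its polar decomposition is $\widetilde U=UQ$, with $U$ Haar and independent of $Q=(\widetilde U^\top\widetilde U)^{1/2}$. Moreover,
$$
\mathbb E\|Q-I\|_{HS}^2\le\mathbb E\|Q^2-I\|_{HS}^2=p(p+1)/n'.
$$
Replacing $U$ by $\widetilde U$ costs at most $\sum_i\mathbb E|(Q-I)\theta_i|^2/(2\delta^2)=O(m/n)$ in Kullback–Leibler divergence. By Pinsker's inequality, the cost in total variation is $o(1)$.

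Let $u_l$ be the rows of $\widetilde U$, and set $\eta_l:=b|u_l|/\delta$ and $\omega_l:=u_l/|u_l|$. After division by $\delta$, coordinate $l$ of example $i$ is
$$
s_{il}+N(0,1),\qquad s_{il}:=\eta_l\langle\theta_i,\omega_l\rangle/b,
$$
and the noises are independent.

*Step 4. Replace means by signs.* Draw conditionally independent signs $\xi_{il}$ with means $\langle\theta_i,\omega_l\rangle/b$. Replace the entries by $R_{il}:=\eta_l\xi_{il}+N(0,1)$.

Given the latent vectors, bound the Kullback–Leibler divergence of one new entry from the old one by $\log(1+\chi^2)$. Dropping subscripts, this equals
$$
\log\mathbb E\exp\{(\eta\xi-s)(\eta\xi'-s)\},
$$
where $\xi'$ is an independent copy of $\xi$. The exponent has mean zero and absolute value at most $4\eta^2$. The display is therefore at most $C\eta^4$, by Taylor's formula if $\eta\le1$ and directly otherwise. The total cost is at most $Cmn'\,\mathbb E\eta_1^4=O(m/n)$.

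*Step 5. Compare with erasures.* Let $\mathsf H$ be a uniform bit selecting the hypothesis, and reveal all $\eta_l$. Given these, the magnitudes $|R_{il}|$ are mutually independent and independent of $(\mathsf H,Y,\theta,\omega,\xi)$. Given also the magnitudes, the sign of $R_{il}$ is $\xi_{il}$ multiplied by an independent sign with mean $\rho_{il}:=\tanh(\eta_l|R_{il}|)$.

We use the following inequality of Ahlswede and Gács (1976). If $\xi$ is a sign and $\zeta$ is an independent sign with mean $\rho$, then
$$
I(\mathsf H;\xi\zeta)\le\rho^2I(\mathsf H;\xi). \tag{B.2}
$$
To verify it, let $\psi(x)$ be the divergence of a sign with mean $x$ from a fair sign. Since $\psi''(x)=1/(1-x^2)$, the function $\rho^2\psi(x)-\psi(\rho x)$ is convex. Jensen's inequality at $x=\mathbb E(\xi\mid\mathsf H)$ gives (B.2).

The right side of (B.2) is the information obtained by revealing $\xi$ with probability $\rho^2$ and erasing it otherwise. Apply (B.2) to one entry at a time, conditionally on all other observations. By the chain rule, the information about $\mathsf H$ does not decrease when every sign of $R_{il}$ is replaced by this erasure observation of $\xi_{il}$.

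Let $\Gamma$ be the bipartite graph of revealed pairs $(i,l)$ between examples and coordinates. The triple $(\Gamma,\eta,|R|)$ is independent of $(\mathsf H,Y,\theta,\omega,\xi)$. Given $\eta$, the edges are independent, with probabilities $\mathbb E(\rho_{il}^2\mid\eta)\le\eta_l^2(1+\eta_l^2)$. The $\eta_l$ are independent and satisfy $\mathbb E\eta_l^{2j}\le C_jn^{-j}$. Hence any fixed set of $e$ edges is present with probability at most $C_en^{-e}$.

*Step 6. Analyze the sparse graph.* Call $\Gamma$ *good* if it is a forest in which every component contains fewer than $v$ examples.

If a component contains at least $v$ examples, then $\Gamma$ contains a tree with $v$ examples and $q\le v-1$ coordinates. The expected number of such trees is at most
$$
C\sum_{q<v}m^vn^qn^{-(v+q-1)}\le Cm^v/n^{v-1}.
$$
Otherwise, any cycle has $j$ examples and $j$ coordinates for some $2\le j<v$. The expected number of these cycles is $O(m^2/n^2)$. Thus
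$$
\mathbb P(\Gamma\text{ is not good})\le Cm^v/n^{v-1}+o(1). \tag{B.3}
$$

Fix a good $\Gamma$. The joint law of the labels and the revealed signs is determined by the numbers
$$
\mathbb E\Big[\mathbf 1\{Y=y\}\prod_{il\in\Gamma'}\xi_{il}\Big]=b^{-|\Gamma'|}\,\mathbb E\Big[\mathbf 1\{Y=y\}\prod_{il\in\Gamma'}\langle\theta_i,\omega_l\rangle\Big],
$$
where $y\in[k]^m$ and $\Gamma'$ ranges over subsets of the edges.

The $\omega_l$ are independent and uniform on the sphere. For a set $J$ of examples, averaging $\prod_{i\in J}\langle\theta_i,\omega_l\rangle$ over $\omega_l$ gives a constant times the sum, over perfect matchings of $J$, of $\prod\langle\theta_i,\theta_j\rangle$.

Every resulting term is the moment (2.1) of a graph on $[m]$ whose edges correspond to edge-disjoint paths in $\Gamma$. That graph is a forest with components of size below $v$. By (B.1), its moment is the same under both hypotheses.

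A good graph therefore gives no information about $\mathsf H$, and
$$
I(\mathsf H;\text{observations})\le(\log2)\,\mathbb P(\Gamma\text{ is not good}).
$$
Pinsker's inequality gives $\operatorname{TV}^2\le2I$. Combining this with (B.3) and the errors in Steps 1–4 proves Theorem 2. ∎

### B.2 Proof of Proposition 2

Lemma 1 gives $\varepsilon_\infty\ge d(g^\flat)$ for every $g\in\mathcal C$.

Conversely, choose rules $F_j$ and $g_j\in\mathcal C$ that agree on trees of size at most $j$, with $d(F_j)\to\varepsilon_\infty$. Along a subsequence, $g_j\to g\in\mathcal C$. Hence $t(T,F_j)\to t(T,g)$ for every $T$.

Choose $\tau_1,\dots,\tau_s$ such that the vectors $c_{\tau_l}(g)$ form a basis of $S(g)$. Let $D$ and $D_j$ be the matrices with columns $c_{\tau_l}(g)$ and $c_{\tau_l}(F_j)$. By (2.2), $D_j^\top D_j\to D^\top D$. Also by (2.2), every moment of $(Y,D_j^\top X)$ under $F_j$ converges to the corresponding moment of $(Y,D^\top X)$ under $g$.

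The same then holds in the orthonormal coordinates given by $D_j(D_j^\top D_j)^{-1/2}$ and $D(D^\top D)^{-1/2}$. Polynomials are dense in $L^2(\gamma_s)$, so in these coordinates the rules $F_j^{\operatorname{range}D_j}$ converge weakly to $g^\flat$. Lemma 6 gives
$$
\varepsilon_\infty\le\limsup_jd\big(F_j^{\operatorname{range}D_j}\big)\le d(g^\flat).\qquad∎
$$

### B.3 Proof of Theorem 1 and Corollary 1

*Part 1. The tree test.* Fix $\varepsilon'\in(\varepsilon_v,\varepsilon)$. We claim that there is $\kappa>0$ such that
$$
\max_{|T|\le v}|t(T,F)-t(T,g)|\ge\kappa\qquad\text{whenever }d(F)\ge\varepsilon',\ g\in\mathcal C. \tag{B.4}
$$
Suppose instead that the left side tends to zero along a sequence $(F_j,g_j)$. Replace $F_j$ by its conditional expectation on $\operatorname{span}\{c_\tau(F_j):|\tau|\le v\}$. By Lemmas 1 and 6, this preserves the tree moments in (B.4) and does not decrease $d$.

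The dimension of this span is bounded in terms of $k$ and $v$, so the new rules may be placed on one fixed space. Along a subsequence, $F_j\to F$ weakly and $g_j\to g\in\mathcal C$. Then $F$ and $g$ agree on trees of size at most $v$, while $d(F)\ge\varepsilon'$ by upper semicontinuity. This contradicts (3.1).

The test accepts if and only if
$$
\min_{g\in\mathcal C}\max_{|T|\le v}|\widehat t(T)-t(T,g)|\le\kappa/2.
$$
For $m\ge Ln^{1-1/v}$ with $L\ge v$, we have $n^{j-1}/m^j\le1/L$ for all $j\le v$. By Proposition 1 and Chebyshev's inequality, a large constant $L$ makes all estimates accurate to $\kappa/4$ with probability at least $0.9$.

On this event the test accepts under $H_0$. Under $H_1$, Lemma 6 gives $d(f)\ge\varepsilon'$ for large $n$, so the test rejects by (B.4).

For unknown $\Sigma$, fix $\zeta\in(0,1)$. With $Cn/\zeta^2$ auxiliary covariates, $\|M-I\|\le\zeta$ holds with probability at least $0.9$ (Vershynin, 2018, Theorem 4.6.1). Condition on this event, and choose $\zeta$ so that the bias in Proposition 1 is at most $\kappa/8$. The same argument applies.

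*Part 2. The sublinear lower bound.* By (3.1), there are a rule $F$ with $d(F)>\varepsilon$ and a function $g\in\mathcal C$ that agree on all trees of size below $v$. Add irrelevant coordinates so that they have the same dimension.

By Lemma 7, any valid test forces $\operatorname{TV}(P_F,P_g)\ge1/3$. For $v=1$, this gives $m\ge1$. For $v\ge2$, Theorem 2 gives $m\ge cn^{1-1/v}$.

*Part 3. The linear regime.* For the upper bound, cover $\mathcal C$ by finitely many small balls and approximate their centers in $L^1$ by Lipschitz rules. We have $\mathbb E|(U-U')^\top X|\le\|U-U'\|_{HS}$, and the frames have a $\delta$-net of size at most $(C/\delta)^{nr}$. Hence $\mathcal C_n$ has an $\varepsilon/4$-net of size $e^{Cn}$.

By Hoeffding's inequality, $O(n)$ examples estimate the distances from $f$ to all members of the net within $\varepsilon/8$, with probability at least $2/3$. Accept if the smallest estimate is at most $\varepsilon/2$.

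For the lower bound, Proposition 2 gives $g\in\mathcal C$ with $d(g^\flat)>\varepsilon$. We use a second-moment argument for hidden directions, as in Diakonikolas, Kane and Stewart (2017). Let $s=\dim S(g)$. Write $U=(U_1,V)$ according to $S(g)\oplus S(g)^\perp$, and reveal $U_1$. An example becomes $(Y,Z,X^\perp)$, with $Z=U_1^\top X$ and $X^\perp\in\mathbb R^{n-s}$.

Under $g^\flat$, the vector $X^\perp$ is standard Gaussian and independent of $(Y,Z)$. Relative to this law, an example from $g$ has likelihood ratio
$$
1+h_V:=g_Y(Z,V^\top X^\perp)/g^\flat_Y(Z),\qquad\text{with}\quad\mathbb E(1+h_V)^2\le k.
$$
Given $(Y,Z)$, the function $h_V$ has mean zero. It is also orthogonal to linear functions of $X^\perp$, by Lemma 1. Thus (H3) gives $|\mathbb E\,h_Vh_{V'}|\le k\|V^\top V'\|_{HS}^2$.

For independent Haar frames $V,V'$ in $\mathbb R^{n-s}$ and $2mkr^2<n-s$, it follows that
$$
1+\chi^2\le\mathbb E\exp\{mk\|V^\top V'\|_{HS}^2\}\le\Big(1-\frac{2mkr^2}{n-s}\Big)^{-1/2}.
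$$
The last step applies Hölder's inequality to the at most $r^2$ entries. It also uses that the even moments of a spherical coordinate are at most those of $N(0,1/(n-s))$.

For $m\le(n-r)/(20kr^2)$, we obtain $\operatorname{TV}(P_g,P_{g^\flat})<1/3$. Lemma 7 completes the proof. ∎

*Proof of Corollary 1.* If $g=g^\flat$ for all $g\in\mathcal C$, then $\varepsilon_\infty=0$, and Part 1 applies to every $\varepsilon>0$ for some $v$. If $g\ne g^\flat$ for some $g$, then $g^\flat$ is not deterministic. Lemma 6 gives $d(g^\flat)>0$, and Part 3 gives $m_n\asymp n$ for small $\varepsilon$. ∎

### B.4 Proof of Theorem 3

We need a stability estimate for first moments and a construction that cancels moments. Constants in this subsection may depend on $k$, $K$ and $L$.

**Lemma 4.** *Let $g=\arg\max_a\ell_a$ for distinct affine functions on $\mathbb R^n$. Suppose a rule $F$ satisfies $|\mathbb E(F_a-g_a)|\le\delta$ and $|\mathbb E(F_a-g_a)X|\le\delta$ for all $a$, where $\delta\le1$. Then $\mathbb P\{Y\ne g(X)\}\le C\delta^{4^{1-k}}$.*

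*Proof.* For $\mathcal A\subset[k]$, let $e(\mathcal A)$ be the probability that exactly one of $Y$ and $g(X)$ lies in $\mathcal A$. Suppose $|\mathcal A|\ge2$, and let $\Delta$ be the $L^2$ diameter of $\{\ell_a:a\in\mathcal A\}$. After subtracting a common affine function, $\|\ell_a\|_{L^2}\le\Delta$ for $a\in\mathcal A$.

Since $g_a-F_a=\sum_b(g_aF_b-g_bF_a)$,
$$
\sum_{a,b\in\mathcal A}\mathbb E[g_aF_b(\ell_a-\ell_b)]=\sum_{a\in\mathcal A}\mathbb E[(g_a-F_a)\ell_a]-\sum_{a\in\mathcal A,\,b\notin\mathcal A}\mathbb E[(g_aF_b-g_bF_a)\ell_a].
$$
By the hypothesis and Cauchy–Schwarz, the right side is at most $C\Delta\{\delta+e(\mathcal A)^{1/2}\}$.

Every term on the left is nonnegative, since $\ell_a\ge\ell_b$ on $\{g=a\}$. A nonzero affine function satisfies $\mathbb P\{|\ell(X)|\le s\|\ell\|_{L^2}\}\le Cs$. Consequently, $\mathbb E(u|\ell|)\ge c\|\ell\|_{L^2}(\mathbb Eu)^2$ whenever $0\le u\le1$. For $a,b\in\mathcal A$ with $\|\ell_a-\ell_b\|_{L^2}\ge\Delta/k$, this gives
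$$
\mathbb E(g_aF_b)\le C\{\delta+e(\mathcal A)\}^{1/4}.
$$

The graph on $\mathcal A$ joining functions at distance below $\Delta/k$ is disconnected. So $\mathcal A$ splits into two nonempty sets with all cross distances at least $\Delta/k$. Each part $\mathcal A'$ satisfies $e(\mathcal A')\le C\{\delta+e(\mathcal A)\}^{1/4}$. Starting from $e([k])=0$, every singleton is reached after at most $k-1$ splits. Summing $e(\{a\})$ over $a$ proves the lemma. ∎

**Lemma 5.** *Fix $K\ge1$ and $L\ge0$, and let $p=1+L(K+1)$. Use the labels $0,\dots,p$. Let $g(z)$ be the largest $j$ with $z_j>0$, or $0$ if there is none. For all small $\sigma>0$, there is a rule $F$ on $\mathbb R^p$ such that*
$$
1-\mathbb E\max_aF_a\ge c\sigma,\qquad|\mathbb E(F_a-g_a)\varphi|\le C\sigma^{2^{L+1}}\|\varphi\|_{L^2}
$$
*for all labels $a$ and all polynomials $\varphi$ of degree at most $K$.*

*Proof.* For $0\le a<j\le p$, choose a closed ball $D_{aj}$ in the hyperplane $\{z_j=0\}$ on which all other coordinates are nonzero. Choose it so that, nearby, $g=j$ when $z_j>0$ and $g=a$ when $z_j<0$. These balls are disjoint, and hence so are sufficiently thin cylinders over them.

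The *error* of label $a$ is the functional $\lambda_a(\varphi):=\mathbb E(F_a-g_a)\varphi$ on polynomials of degree at most $K$. The errors always sum to zero over the labels.

*Initial perturbation.* On the cylinder over $D_{01}$ with $|z_1|<\sigma$, replace the label by a fair choice between $0$ and $1$. This gives the first inequality, and this cylinder will not be changed again. The first-order contributions of its two halves cancel. Hence $\lambda_0$ and $\lambda_1$ are $O(\sigma^2)$, and the other errors vanish.

*Moving a boundary.* Let $P$ be a small polynomial of degree at most $K$ in the coordinates $z'$ of $\{z_j=0\}$. Over $D_{aj}$, move the boundary from $z_j=0$ to $z_j=P(z')$. Writing $\gamma_p$ also for the Gaussian density, this changes $\lambda_a(\varphi)$ by
$$
\int_{D_{aj}}\varphi(z',0)P(z')\gamma_p(z',0)\,dz'+O(\|P\|_{L^2}^2\|\varphi\|_{L^2}),
$$
and changes $\lambda_j(\varphi)$ by the opposite amount.

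Let $\Lambda_j$ be the space of functionals that depend only on the restriction of $\varphi$ to $\{z_j=0\}$. The integral is a positive definite bilinear form on these restrictions. So every $\mu\in\Lambda_j$ arises as the first-order term for some $P$ with $\|P\|_{L^2}\le C\|\mu\|$.

*Squaring the error.* Suppose that only the labels $0,\dots,J$ have errors, all of norm at most $\rho$. A polynomial of degree at most $K$ that vanishes on $K+1$ coordinate hyperplanes is zero. Hence $\Lambda_{J+1}+\dots+\Lambda_{J+K+1}$ is the whole dual space.

Use one fixed linear decomposition map to write
$$
\lambda_a=\sum_{j=J+1}^{J+K+1}\lambda_{aj},\qquad\lambda_{aj}\in\Lambda_j.
$$
By linearity, $\sum_{a\le J}\lambda_{aj}=0$ for each $j$.

Move the boundary over each $D_{aj}$ so that the first-order change in $\lambda_a$ is $-\lambda_{aj}$. This cancels the old errors. The first-order change for a new label $j$ is $\sum_a\lambda_{aj}=0$. All errors are now $O(\rho^2)$ and concern only the labels up to $J+K+1$.

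Starting with $J=1$ and $\rho=C\sigma^2$, perform $L$ such rounds. Each ball is used at most once, and the final error is $O(\sigma^{2^{L+1}})$. ∎

*Proof of Part 1.* By Proposition 1, $C\sqrt n/\kappa^2$ examples estimate all tree moments of size at most two within $\kappa\in(0,1)$, with probability at least $2/3$. Accept if the estimates are within $\kappa$ of the moments of some linear classifier $g$ on $\mathbb R^n$. When the estimates are accurate, the test accepts under $H_0$, by continuity of tree moments.

Suppose the estimates are accurate and the test accepts. Let $D_f$ and $D_g$ have columns $\mathbb Ef_aX$ and $\mathbb Eg_aX$. The class probabilities differ by at most $2\kappa$, and $\|D_f^\top D_f-D_g^\top D_g\|\le2k\kappa$.

Positive semidefinite matrices satisfy $\|A^{1/2}-B^{1/2}\|\le\|A-B\|^{1/2}$ (Bhatia, 1997, Theorem X.1.1). By polar decomposition, some orthogonal matrix $O$ therefore satisfies $\|D_f-OD_g\|\le\sqrt{2k\kappa}$.

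For small $\kappa$, Lemma 4 applied to $g(O^\top\cdot)$ shows that $f$ is within $C\kappa^{2\cdot4^{-k}}$ of the class. Taking $\kappa=c\,\varepsilon^{4^k/2}$ proves the upper bound.

A balanced halfspace and a fair coin on two labels have the same one-vertex moments, and the coin has $d\ge1/2$. Thus $\varepsilon_1\ge1/2$, and Theorem 1 gives the matching lower bound.

*Proof of Part 2.* Apply Lemma 5 with $K=\lceil4/\alpha\rceil$ and $\sigma=n^{-2^{-L-1}}$. Its classifier $g$ is the limit, as $N\to\infty$, of the linear classifiers with scores $\ell_0=0$ and $\ell_j=N^jz_j$. Any surplus labels receive distinct constant scores tending to $-\infty$. Hence, after relabeling and adding irrelevant coordinates, $g\in\mathcal L_k$.

Lemma 6 gives $d(F)\ge c\sigma$. Apply Lemma 2 with $B=k$, $\beta\le C/n$ and $\bar m=n^{1-\alpha}$. For $m\le n^{1-\alpha}$,
$$
\operatorname{TV}(P_F,P_g)\le Cn^{1-\alpha}\big\{n^{-1}+n^{-\alpha(K+1)/4}+e^{-\bar m/2}\big\}\to0.
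$$
Lemma 7, with $\varepsilon=c\sigma/2$, proves the claim. ∎

## Appendix C. Additional Lemmas, Proofs and Examples

**Proof of Lemma 1.** For part 1, induction on $|\tau|\le v$ gives $c_\tau(F^W)=\Pi_Wc_\tau(F)=c_\tau(F)$. The first identity in (2.2) then gives equality of the tree moments.

For part 2, every polynomial $q$ on $S$ is a linear combination of products of the functions $\langle\cdot,c_\tau\rangle$. Hence $\mathbb E[XF_a(X)q(\Pi_SX)]\in S$. The claim follows from the density of polynomials in $L^2$.

For part 3, $t(T,F)$ is a polynomial in finitely many moments of the functions $F_a$. ∎

**Lemma 6.** *For every rule $F$ and subspace $W$,*
$$
1-\mathbb E\max_aF_a\le d(F)\le d(F^W).
$$
*In each fixed dimension, $d$ is weakly upper semicontinuous. For a rule on $\mathbb R^n$ with $n\ge2r$,*
$$
d(F)\le\operatorname{dist}(F,\mathcal C_n)\le d(F)+\lfloor n/r-1\rfloor^{-1/2}.
$$

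*Proof.* Any prediction based on $(X,G)$ is correct with probability at most $\mathbb E\max_aF_a$. The law of $(Y,\Pi_WX)$ is the same under $F$ and $F^W$, so restricting to $A=A\Pi_W$ gives $d(F)\le d(F^W)$. Upper semicontinuity holds because $d$ is an infimum of weakly continuous functions. Taking $A=U^\top$ gives $d(F)\le\operatorname{dist}(F,\mathcal C_n)$.

For the last inequality, fix $g$ and $A$, and put $B=(I-AA^\top)^{1/2}$ and $L=\lfloor n/r-1\rfloor$. Choose frames $V_1,\dots,V_L\in\mathbb R^{n\times r}$ with mutually orthogonal ranges in $\ker A$. The functions $g(Ax+BV_l^\top x)$ belong to $\mathcal C_n$.

Given $AX$, their indicator vectors are independent, with common mean $(\mathbb E_G\,g_a(AX+BG))_a$. Their average is therefore within $L^{-1/2}$ of that mean in $L^2$. Since $|F|\le1$, one of these functions has error at most $\mathbb P\{Y\ne g(AX+BG)\}+L^{-1/2}$. ∎

**Lemma 7.** *Suppose that Assumption 1 holds and that some test with $m$ examples solves (1.1). If $F$ is a rule on $\mathbb R^p$ with $p\le n$ and $d(F)>\varepsilon$, then $\operatorname{TV}(P_F,P_g)\ge1/3$ for every $g\in\mathcal C$.*

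*Proof.* The test accepts with probability at least $2/3$ under $P_g$. It suffices to show that it rejects each rule $\bar F:=F(U^\top\cdot)$ with probability at least $2/3$. By Lemma 6, $\operatorname{dist}(\bar F,\mathcal C_n)>\varepsilon$.

Partition $\mathbb R^n$ into dyadic cubes of side $2^{-j}$. Split each cube into $k$ pieces whose Gaussian measures are the integrals of $\bar F_1,\dots,\bar F_k$ over that cube. The resulting functions $f_j$ converge weakly to $\bar F$.

The class $\mathcal C_n$ is compact in $L^1$, being a continuous image of $\mathcal C$ times the set of frames. Weak convergence is uniform on compact sets, so $\operatorname{dist}(f_j,\mathcal C_n)>\varepsilon$ for large $j$. The test rejects these $f_j$ with probability at least $2/3$.

The rejection probability under a rule $\bar F$ has the form
$$
\sum_{y\in[k]^m}\int\psi(x_1,\dots,x_m,y)\prod_i\bar F_{y_i}(x_i)\,d\gamma_n^{\otimes m},\qquad0\le\psi\le1.
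$$
Approximating $\psi$ in $L^1$ by finite sums of product functions shows that this expression is weakly continuous in $\bar F$. The claim follows by letting $j\to\infty$. ∎

**Details for Example 2.** Suppose that $F$ agrees with $g$ on trees of size at most $q+1$. Let $c(F)=\mathbb EF_1X$ and $c(g)=\mathbb Eg_1Z\ne0$. The one-edge tree gives $|c(F)|=|c(g)|$. Stars with all labels equal to $1$ give
$$
\mathbb E[F_1\langle X,c(F)\rangle^j]=\mathbb E[g_1(Zc(g))^j],\qquad0\le j\le q.
$$
Let $F'$ be the rule on $\mathbb R$ obtained by conditioning on the standard Gaussian variable $\langle X,c(F)\rangle/c(g)$. Then $\mathbb E[(g_1-F_1')P]=0$. The integrand is nonnegative, so $F'=g$, and $d(F)\le d(F')=0$. Thus $\varepsilon_{q+1}=0$.

Next choose $x_0<\dots<x_q$, one in each open interval on which $P$ has constant sign. The divided-difference weights $w_i=\prod_{j\ne i}(x_i-x_j)^{-1}$ alternate in sign. They annihilate polynomials of degree below $q$, also after a common translation of the nodes.

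For small $s>0$, put
$$
\psi(z):=\frac1{\gamma_1(z)}\sum_iw_i\mathbf 1\{x_i\le z\le x_i+s\}.
$$
For a sufficiently small nonzero $\kappa$ of the appropriate sign, $F_1:=g_1-\kappa\psi$ and $F_2:=1-F_1$ define a nondeterministic rule. It has the same moments of degree below $q$ as $g$, and hence the same tree moments of size at most $q$. Lemma 6 gives $\varepsilon_q\ge d(F)>0$. ∎
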